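# Complete systolic freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $n\ge3$ we make all systoles of dimensions $2,\dots,n-1$ arbitrarily large, simultaneously and for all coefficient systems. This costs arbitrarily little volume and does not shorten the 1-systole. In particular, $\mathbb{CP}^2$ is systolically free mod 2 and $\mathbb{RP}^3$ is $(1,2)$-systolically free mod 2. On a simply connected manifold, the systoles and the volume can be prescribed exactly and independently.

## 1. Introduction

Let $(X,g)$ be a closed Riemannian $n$-manifold. The systole $\mathrm{sys}_k(g;G)$ is the infimal $k$-volume of a Lipschitz cycle that is nonzero in $H_k(X;G)$. It is infinite if this group vanishes. Gromov [G1] proved that the volume of an essential manifold bounds its homotopy 1-systole. The failure of such bounds for higher systoles is called *systolic freedom*.

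**Previous results.** Over $\mathbb Z$, Katz and Suciu [KS] proved that every manifold is free in any one dimension $2\le k<n$, provided torsion classes are ignored. Babenko and Katz [BK] and Babenko [B2] proved freedom of the product $\mathrm{sys}_k\,\mathrm{sys}_{n-k}$ for one $k$. Katz [K] treated two adjacent products at once, under topological hypotheses.

Over $\mathbb Z/2$, Gromov conjectured that the inequalities hold. Freedman [Fr] gave counterexamples, including $S^1\times S^2$ and $S^2\times S^2$, and Chen [C] added $\mathbb{RP}^3\#\mathbb{RP}^3$. Freedman and Hastings [FH] and Frączyk and Lowe [FL] obtained power-law freedom on special sequences of manifolds of varying topology.

To my knowledge, the following questions have remained open.

1. Does $\mathbb{RP}^3$ satisfy $\mathrm{sys}_1\,\mathrm{sys}_2\le C\,\mathrm{vol}$ mod 2? (Bérard-Bergery and Katz [BeK]; see [KS, §2].)
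2. Does $\mathbb{CP}^2$ have metrics of arbitrarily small volume in which every surface of area at most 1, orientable or not, is null-homotopic? (Freedman [Fr, §2].)
3. Is every $n$-manifold $k$-systolically free mod 2 for $2\le k<n$? ([KS, §7].)
4. Can $k$-systolic freedom hold for several $k\le n/2$ at once? ([K, Question 2.4].)
5. What is the image of the systolic map $g\mapsto(\mathrm{sys}_1,\dots,\mathrm{sys}_n)$? ([K, Question 2], following Gromov [G2, p. 268].)

**New results.** Write $\mathcal H^k$ for Hausdorff measure.

**Theorem A.** *Let $(X,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge3$, and let $\varepsilon,L>0$. There is a smooth metric $g$ on $X$ with the following properties.*

*(a) $\mathrm{vol}(g)\le \mathrm{vol}(g_0)+\varepsilon$.*

*(b) Every loop of $g$-length $\ell\le L$ is freely homotopic to a loop of $g_0$-length at most $\ell$.*

*(c) Let $2\le k\le n-1$, and let $Z\subset X$ be compact with $\mathcal H^k_g(Z)\le L$. Then for every local coefficient system $G$, the maps $H_k(Z;G)\to H_k(X;G)$ and $H^k(X;G)\to H^k(Z;G)$ are zero.*

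Part (c) bounds the supports of cycles, without counting multiplicities. It covers torsion classes, torsion coefficients, and all covering spaces of $X$.

**Corollary 1.** *Use coefficients $\mathbb Z$ or $\mathbb Z/2$. Let $\mathrm{sys}_1$ be the homology or the homotopy 1-systole, and put $\mathfrak S(X)=\inf_g \mathrm{vol}/\mathrm{sys}_1^n$. For all $t_1,\dots,t_{n-1}>0$,*
$$\inf\{\mathrm{vol}(g):\ \mathrm{sys}_k(g)\ge t_k\text{ for }1\le k\le n-1\}=\mathfrak S(X)\,t_1^n .$$

The inequality $\ge$ holds by definition. For $\le$, apply Theorem A with $L=\max t_k$ to a metric with $\mathrm{sys}_1\ge t_1$ and volume close to $\mathfrak S(X)t_1^n$.

Thus the higher systoles contribute nothing to lower bounds on volume, on any manifold. The answer to Question 1 is no, and the answers to Questions 3 and 4 are yes. Also, a lower bound on $\mathrm{sys}_1$ alone does not imply the almost-rigidity estimate of Alpert, Balitskiy and Guth. This answers the first part of the question in [ABG, §1].

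**Corollary 2.** *Let $g$ be as in Theorem A. Consider a map from a compact $k$-dimensional polyhedron to $X$ whose image has $\mathcal H^k_g$-measure at most $L$. If $3\le k\le n-1$, the map is homotopic into the $(k-1)$-skeleton. If $k=2$ and $X$ is simply connected, it is null-homotopic.*

In each case the only obstruction is pulled back from a degree $k$ class on $X$, with coefficients in $\pi_k(X,X^{(k-1)})$ or $\pi_2(X)$ respectively. It vanishes by (c). Taking $g_0$ small answers Question 2 affirmatively.

The second theorem answers Question 5 for simply connected manifolds.

**Theorem B.** *Let $X$ be closed and simply connected, of dimension $n\ge3$. Put $J=\{k\ge1: H_k(X;\mathbb Z)\ne0\}$. For any positive numbers $(t_k)_{k\in J}$ there is a smooth metric with $\mathrm{sys}_k(g;\mathbb Z)=t_k$ for all $k\in J$. Here $\mathrm{sys}_n=\mathrm{vol}$.*

The construction gives no curvature bounds. It does not conflict with the stable systolic inequalities of [G1], since a real cycle of small mass can have large support.

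**Method.** We map $X$ diagonally into a product of $N$ small $(k-1)$-connected complexes, twisted by $\pi_1X$. A cohomology class of $X$ can be recovered from any one factor, so a nontrivial $k$-cycle must be visible in all of them. The image of $[X]$ splits into terms involving different sets of factors. We cancel almost all the volume of these terms by gluing copies along a graph of large girth and imposing sparse linear relations. Finally we pull a metric back to $X$.

Pulling back polyhedral metrics is Babenko's technique [B1]. Gluing copies of a cycle along a graph of large girth comes from Babenko and Balacheff's work on the 1-systole [BB]. Freedman [Fr] introduced expansion into the mod 2 problem. The sparse relations are an integral version of Gallager's parity-check codes, used as in linear secret sharing. The splitting of the diagonal is the Eilenberg–Mac Lane decomposition into cross-effects.

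## 2. Conventions and a rounding lemma

Fix a smooth triangulation of $X$. Let $\pi=\pi_1X$, and let $\mathcal O$ be the orientation module of $X$.

A *space* is a quotient $B=\tilde B/\pi$ of a countable, simply connected, free $\pi$-CW complex. A *map of spaces* is a map induced by a specified equivariant map, so it is an isomorphism on $\pi_1$. Every $\mathbb Z\pi$-module gives a local system on every space, and on anything mapping to a space. Homology has coefficients in $\mathcal O$ unless stated otherwise.

A *prism complex* is a finite regular CW complex $P$ of dimension at most $n$ with the following structure. Each component has a continuous map $\beta$ to a product $\Delta_1\times\Delta_2\times\Delta_3$ of regular Euclidean simplices, and $\beta$ maps each closed cell isomorphically onto a face. The dimensions and the edge lengths $\ell_1,\ell_2,\ell_3$ of these simplices are arbitrary and may depend on the component.

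We give $P$ the pulled-back metric and compute Hausdorff measure cell by cell. A cell that is a product of simplices of dimensions $d_1,d_2,d_3$ has *weight* $\ell_1^{d_1}\ell_2^{d_2}\ell_3^{d_3}$, which is at least its volume. The *mass* of a cellular chain $\sum a_c\,c$ is $\sum|a_c|\,\mathrm{weight}(c)$. A subcomplex is *$(i,L)$-small* if it has dimension at most $i$ and its $i$-cells have total weight at most $L$.

We need a version of the Federer–Fleming deformation whose constant does not depend on the three scales.

**Lemma 1.** *There is a constant $C_n$ with the following property. If $i\ge1$ and $Z\subset P$ is compact with $\mathcal H^i(Z)\le L$, then the inclusion of $Z$ is homotopic to a map into an $(i,C_nL)$-small subcomplex.*

*Proof.* It suffices to treat one component. Write $x_v$ for the barycentric coordinates of $\beta(x)$. Put $a=1/(2n+2)$, and choose independent numbers $\theta_v$ uniformly in $[0,a]$. Let $m_r(x)$ be the maximum of $x_v+\theta_v$ over the vertices $v$ of $\Delta_r$, and let $I_r(x)$ be the set of maximizers.

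Since $\dim P\le n$, we have $m_r(x)\ge2a$. Hence $x_v>0$ for $v\in I_r(x)$. The triple $I(x)=(I_1(x),I_2(x),I_3(x))$ therefore determines a closed face $c(x)$ of the smallest closed cell containing $x$.

For $0<t<a$, let $\rho_t(x)$ be the point of this smallest cell whose coordinates in the $r$th factor are proportional to
$$\max\{0,\ x_v+\theta_v-m_r(x)+t\}.$$
Zero coordinates remain zero, so $\rho_t$ is a continuous self-map of $P$, linearly homotopic to the identity. For $x'$ near $x$ and all small $t$, we have $\rho_t(x')\in c(x)$. By compactness, $\rho_t(Z)\subset E:=\bigcup_{x\in Z}c(x)$ for small $t$.

Fix a triple $I$ describing a face of dimension $d\le n$ and weight $w$, and pick $v_r\in I_r$. If $I(x)=I$, then
$$\phi_I(x):=\big(\ell_r(x_v-x_{v_r})\big)_{r,\ v\in I_r\setminus v_r}=\big(\ell_r(\theta_{v_r}-\theta_v)\big)_{r,\ v\in I_r\setminus v_r}\in\mathbb R^d .$$
The random vector on the right has density at most $a^{-d}/w$. On each cell, $\phi_I$ is Lipschitz with a constant depending only on $n$.

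Let $Z_I$ be the set of points of $Z$ at which all coordinates in $I$ are positive. Apply the inequality $\int\#\phi^{-1}(y)\,dy\le \mathrm{Lip}(\phi)^d\,\mathcal H^d(\text{domain})$ from [Fe, 2.10.11]. It shows that the expected number of $x\in Z$ with $I(x)=I$ is at most $C(n)\mathcal H^d(Z_I)/w$.

Each point lies in at most $2^{n+3}$ sets $Z_I$. So the $d$-dimensional cells among the $c(x)$, $x\in Z$, have expected total weight at most $C_n\mathcal H^d(Z)$. This is zero for $d>i$. Some choice of $\theta$ therefore makes $E$ an $(i,C_n\mathcal H^i(Z))$-small subcomplex. ∎

## 3. A sparse system of equations

**Lemma 2.** *For every $\mu\ge0$ there is $R\ge1$ with the following property. For every $\gamma$ there are arbitrarily large finite sets $V$, disjoint finite sets $M_1,\dots,M_\mu$, and maps $h_a^\pm:V\to M_a$ satisfying (i) and (ii).*

*(i) Let $\Gamma$ be the bipartite graph with an edge from $v$ to $h_a^\pm(v)$ for each $v$, $a$ and sign. Then $\Gamma$ has girth greater than $\gamma$ and degrees at most $R$.*

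*(ii) For each $T\subset V$ with $|T|\le|V|/10$, there is $\lambda\in\mathbb Z^V$, vanishing on $T$, such that*
$$\sum_v\lambda_v=1,\qquad \sum_v\lambda_v\big(h_a^+(v)-h_a^-(v)\big)=0\ \text{ in }\mathbb Z M_a\ \text{ for every }a.$$

It matters that $R$ does not depend on $\gamma$. Integrality of $\lambda$ is what handles all coefficient groups at once.

*Proof.* The case $\mu=0$ is trivial. Otherwise take $|M_a|=q$ and a set $V_0$ of size $N_0=bq$. The integer $b=b(\mu)$ is chosen below, and $q\to\infty$. Choose all the $h_a^\pm(v)$ independently and uniformly. In $\mathbb Z\oplus\bigoplus_a\mathbb ZM_a$, put
$$x_v=\big(1,(h_a^+(v)-h_a^-(v))_a\big),\qquad x_*=(1,0).$$
Call a subgroup *bad* if it does not contain $x_*$.

*A fixed bad subgroup contains $x_v$ with probability at most $1/2$.* Write $x_v=x_*+y-y'$ with $y,y'$ independent and identically distributed, and pass to the quotient group. By Cauchy–Schwarz, $\Pr(y'=y+x_*)\le\Pr(y'=y)$. These two events are disjoint.

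*A subgroup generated by some of the $x_v$ is generated by at most $cq$ of them, for an integer $c=c(\mu)$.* Choose a maximal linearly independent subset of the generators. It has at most $\mu q+1$ elements. By Hadamard's inequality, it spans a lattice of covolume at most $(2\mu+1)^{(\mu q+1)/2}$ in its real span. Each further generator that enlarges the lattice at least halves its covolume, and a lattice of integer vectors has covolume at least 1. This proves the claim.

Choose $b\ge10c$ so that $(eb/c)^c\le e^{b/100}$. There are then at most $e^{N_0/100}$ sets $S\subset V_0$ of size at most $cq$. Fix one, and condition on $(x_v)_{v\in S}$. If these vectors generate a bad subgroup, Hoeffding's inequality shows that it contains at least $0.6N_0$ of the other vectors with probability at most $e^{-N_0/50}$. Hence, with probability tending to 1,
$$\text{any }0.7N_0\text{ or more of the }x_v\text{ generate a subgroup containing }x_*. \tag{3.1}$$

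We finish by Erdős's deletion method. The expected number of cycles of length $2l$ is at most $(4\mu^2N_0)^lq^{-l}=(4\mu^2b)^l$, independently of $q$. The endpoint in $M_a$ of a given edge has expected degree at most $1+2b$. Put $R=200\mu(1+2b)$. By Markov's inequality, a given $v$ has a neighbour of degree greater than $R$ with probability at most $1/100$.

For large $q$, we can therefore arrange (3.1) and also obtain (i) by deleting at most $N_0/10$ elements of $V_0$. Let $V$ be what remains. If $|T|\le|V|/10$, then $|V\setminus T|\ge0.81N_0$, and (3.1) gives (ii). ∎

We discard isolated vertices of the $M_a$.

## 4. Negligible classes

**Definition.** A *$(k,L)$-shield* for a space $B$ consists of a map of spaces $f:B\to W$ and a map $p:P\to W$ from a prism complex, such that:

- **(S1)** every loop in a $(1,L)$-small subcomplex of $P$ is null-homotopic in $W$;
- **(S2)** for $2\le i\le k$, every module $G$, every $u\in H^i(B;G)$ and every $(i,L)$-small $E\subset P$, there is $U\in H^i(W;G)$ with $f^*U=u$ and $(p^*U)|_E=0$.

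A class $\zeta\in H_m(B)$ is *$k$-negligible* if, for all $\varepsilon,L>0$, there are a $(k,L)$-shield and a cellular cycle $z$ in $P$ of mass less than $\varepsilon$ with $p_*[z]=f_*\zeta$.

**Lemma 3.**

*(a) Maps of spaces send $k$-negligible classes to $k$-negligible classes.*

*(b) If $(f,p)$ is a $(k,L)$-shield for $B$ with target $W$, and $(f',p')$ is one for $W$, then $(f'f,\ f'p\sqcup p')$ is one for $B$.*

*(c) Suppose that for all $\varepsilon,L$ there are a $(k,L)$-shield and a cycle $z$ of mass less than $\varepsilon$ such that $f_*\zeta-p_*[z]$ is $k$-negligible. Then $\zeta$ is $k$-negligible.*

*(d) The $k$-negligible classes form a subgroup.*

*Proof.* (a) Given $B\to B'$ and a shield for $B$, let $W'$ be the double mapping cylinder of $B'\leftarrow B\to W$, using cellular approximations. It is a space by van Kampen's theorem. Given a class on $B'$, pull it back to $B$ and extend it to $W$ by (S2). By Mayer–Vietoris, the classes on $B'$ and $W$ are restrictions of a class on $W'$. So we have a shield for $B'$, with the same $P$ and $z$.

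(b) Apply (S2) twice.

(c) Choose a shield and a cycle for the remainder, and use (b).

(d) Zero is negligible, with $P=\emptyset$, and negatives are clear. For $\zeta_1+\zeta_2$, choose a shield and a cycle for $\zeta_1$. The remainder $f_*\zeta_2$ is negligible by (a), so (c) applies. ∎

### Twisted products

Fix $2\le k\le n$, and let
$$K=\tilde X\cup\mathrm{Cone}(\tilde X^{(k-1)}).$$
This is a $(k-1)$-connected simplicial complex. The group $\pi$ acts on it and fixes the cone point $*$.

For a $k$-simplex $\tau$ of $\tilde X$, let $\hat\tau=\tau-\mathrm{Cone}(\partial\tau)$. This is an embedded $k$-sphere through $*$. Let $D\subset C_*(K)$ be spanned by the $\hat\tau$ and by the simplices of dimension greater than $k$. Then $C_*(K)=C_*(\mathrm{Cone})\oplus D$ as equivariant chain complexes. The first summand contracts equivariantly to $\mathbb Z*$, and $D$ vanishes below degree $k$.

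For a space $B$ and a finite set $S$, define the space
$$B[S]=(\tilde B\times K^S)/\pi .$$
Write $B[d]$ when $S=\{1,\dots,d\}$. The chain complex of its universal cover is equivariantly homotopy equivalent to
$$\bigoplus_{S'\subset S}C_*(\tilde B)\otimes D^{\otimes S'}. \tag{4.1}$$

Let $\chi_v$ be the self-map that sends the $v$th coordinate to $*$. It kills the summands with $v\in S'$ and fixes the others. Call a homology class *full* if every $\chi_v$ kills it. Full classes come from the summand $S'=S$, so
$$\text{a full class in }H_m(B[S])\text{ is zero if }k|S|>m. \tag{4.2}$$

An equivariant $G$-valued cellular $k$-cocycle $\omega$ on $K$ pulls back to a class $[\omega]\in H^k(B[1];G)$, naturally in $B$. It is represented by the cocycle that equals $\omega$ on cells of the form (vertex)$\times$(cell) and vanishes on all other cells. We use the same notation for other fibres.

Let $\mathrm{pr}:B[1]\to B$ be the projection. By (4.1), $\mathrm{pr}^*$ is an isomorphism in degrees below $k$. Since $H_k(C_*(\tilde B)\otimes D)=H_k(D)$ is the lowest homology of that summand, every class of degree $k$ has the form
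$$u=\mathrm{pr}^*u_0+[\omega]. \tag{4.3}$$

## 5. Cancelling the volume

Let $\mathrm{diag}:B[1]\to B[V]$ be the fibrewise diagonal. Let $\iota_v:B[1]\to B[V]$ be the inclusion along the $v$th axis $K_v\subset K^V$.

**Proposition 4.** *Let $2\le k<m\le n$, let $\zeta\in H_m(B[1])$ be full, and let $\varepsilon,L>0$. There are a finite set $V$, a map of spaces $\psi:B[V]\to W$, and a map $p:P\to W$ such that:*

- *$(\psi\circ\mathrm{diag},\,p)$ is a $(k,L)$-shield for $B[1]$;*
- *$P$ contains a cycle $z$ of mass less than $\varepsilon$ with $p_*[z]=\psi_*\sum_{v\in V}\iota_{v*}\zeta$.*

*Proof.* The statement is homotopy invariant, so assume that $B$ is a simplicial complex. Assume also that $L\ge1$. Put $j=m-k\ge1$, and let $\Delta$ be the standard $j$-simplex.

**Step 1: a representative of $\zeta$.** By (4.1), $\zeta$ is represented by a finite sum $z_0$ of terms $\sigma\times c$. Here $\sigma$ is a simplex of $B$ of dimension at most $j$, and $c\in D$. A chosen lift of $\sigma$ trivializes both the bundle and $\mathcal O$ over $\sigma$.

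Let $A$ be the barycentric subdivision of the union of these simplices. Labelling each barycentre by the dimension of its simplex gives a simplicial map $A\to\Delta$. This identifies every $j$-simplex of $A$ with $\Delta$, and so orients it.

Inside an old $j$-simplex, exactly half of the new $j$-simplices have the old orientation. Pair them with the other half. We obtain pairs $\sigma_a^+,\sigma_a^-$ for $1\le a\le\mu$, each lying in an old simplex $\bar\sigma_a$. Then
$$z_0=\sum_{a=1}^\mu(\sigma_a^+-\sigma_a^-)\times c_a+z_1,\qquad c_a=\sum_\tau c_{a\tau}\hat\tau,$$
where every cell of $z_1$ has fibre dimension at least $k+1$.

**Step 2: parameters.** Let $R=R(\mu)$ be given by Lemma 2. Put $\Lambda=L+1$, and let $0<\delta<1/2$, to be chosen in Step 5. Take a graph $\Gamma$ from Lemma 2 with girth greater than $L/\delta$. Put $N=|V|$ and define $\eta$ by
$$N\eta^k=10RL .$$
Take $N$ so large that $\eta\le\delta$. We write an edge as $e=(v,a,\pm)$, orient it away from $v$, and set $\mathrm{sgn}(e)=\pm1$.

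**Step 3: the new base.** Form a cell complex $Y$ from:

- a copy $A_v$ of $A$ for each $v\in V$;
- a simplex $h\times\Delta$ for each $h\in\bigcup_aM_a$;
- a prism $e\times\Delta$ for each edge $e=(v,a,\pm)$, joining $\sigma_a^\pm\subset A_v$ to $h_a^\pm(v)\times\Delta$.

There are evident maps $Y\to\Delta$ and $Y\to\Gamma$.

Define $\varphi:Y\to B$ to be the inclusion on each $A_v$. For $h\in M_a$, send $h\times\Delta$ to the barycentre of $\bar\sigma_a$. On the adjacent prisms, interpolate linearly inside $\bar\sigma_a$. Put $\tilde Y=\varphi^*\tilde B$. Over $h\times\Delta$ and its adjacent prisms we use the trivialization chosen over $\bar\sigma_a$.

**Step 4: the new fibre.** A subscript $v$ denotes a copy in the axis $K_v$. For $h\in M_a$ and each $\tau$ occurring in $c_a$, put
$$w_{h\tau}=\sum_{e\text{ from }v\text{ to }h}\mathrm{sgn}(e)\,\hat\tau_v ,$$
where the sum is over all edges at $h$. This is a cycle in a wedge of at most $R$ spheres.

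Let $\Theta_{h\tau}$ be a simplicial mapping cone of a map from $S^k$ to this wedge representing $w_{h\tau}$. It contains the wedge as a subcomplex, and it carries a chain $b_{h\tau}$ with $\partial b_{h\tau}=w_{h\tau}$. Use one fixed model for each possible number of plus and minus signs. Then the sum of the absolute values of the coefficients of $b_{h\tau}$ is bounded in terms of $R$ and $k$.

Attach $\pi\times\Theta_{h\tau}$ equivariantly to $K^V$, for all $h$ and $\tau$. The resulting $\pi$-complex $K'$ is simply connected. Put
$$W=(\tilde B\times K')/\pi,$$
and let $\psi:B[V]\to W$ be the inclusion. The map $\varphi$ induces $p:(\tilde Y\times K')/\pi\to W$.

**Step 5: the new cycle.** Let $z_{0,v}$ and $z_{1,v}$ be the copies of $z_0$ and $z_1$ over $A_v$ with fibre in $K_v$. In $(\tilde Y\times K')/\pi$, consider the $(m+1)$-chain
$$y=\sum_{e=(v,a,\pm)}\mathrm{sgn}(e)\;e\times\Delta\times c_{a,v}\;-\;(-1)^j\sum_{a,\ h\in M_a,\ \tau}c_{a\tau}\;h\times\Delta\times b_{h\tau}.$$
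Put $z=\sum_vz_{0,v}+\partial y$. Then $p_*[z]=\psi_*\sum_v\iota_{v*}\zeta$.

The initial ends of the prisms cancel the terms $(\sigma_a^+-\sigma_a^-)\times c_{a,v}$. Their terminal ends cancel against the terms $h\times\Delta\times w_{h\tau}$. What remains is
$$z=\sum_vz_{1,v}-\sum_e\mathrm{sgn}(e)\;e\times\partial\Delta\times c_{a,v}-(-1)^j\sum_{a,h,\tau}c_{a\tau}\;h\times\partial\Delta\times b_{h\tau}. \tag{5.1}$$

Let $P$ be the subcomplex generated by the cells in (5.1). The fibre factor of each cell of $P$ is a simplex whose vertices lie in distinct $\pi$-orbits. We make $P$ a prism complex using three maps:

- the map to $\Delta$, with edge length $\Lambda$;
- the map through $\Gamma$ to an interval of length $\delta$, sending $V$ to one end and the $M_a$ to the other;
- the map from the fibre to the simplex spanned by the vertex orbits that occur, with edge length $\eta$.

Every cell in (5.1) has weight at most $\Lambda^j\eta^k\delta$. There are $2\mu N$ edges and at most $2\mu N$ vertices $h$. Therefore
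$$\mathrm{mass}(z)\le CN\Lambda^j\eta^k\delta=10\,CRL\Lambda^j\,\delta ,$$
where $C$ depends only on $z_0$ and $R$. Choose $\delta$ so that this is less than $\varepsilon$.

**Step 6: loops and classes from the base.** Let $E\subset P$ be $(i,L)$-small, where $1\le i\le k$. Its image $E'$ in $Y$ is a subcomplex of dimension at most $i$. Each $i$-cell of $E'$ is the image of an $i$-cell of $E$ whose fibre factor is a point.

Such a cell cannot lie over a vertex of $\Gamma$, since its weight would be $\Lambda^i>L$. So it lies over an edge and has weight at least $\delta$. There are at most $L/\delta$ such cells. By the girth condition, their edges form a forest.

Let $x$ be a leaf of this forest, with edge $e$. Each $i$-cell $e\times\rho$ of $E'$ has the free face $x\times\rho$. Collapse these cells and repeat. This collapses $E'$ to a complex of dimension less than $i$.

The composite $E\to W\to B$ factors through $E'$. For $i=1$, this proves (S1). For $i\ge2$, it shows that every degree $i$ class pulled back from $B$ vanishes on $E$. By (4.3), it remains to prove (S2) for $i=k$ and $u=[\omega]$.

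**Step 7: classes from the fibre.** Call a $k$-cell *vertical* if it lies over a vertex of $Y$. Each vertical cell has weight $\eta^k$, so $E$ contains at most $N/(10R)$ of them.

Let $T$ be the set of $v\in V$ such that $E$ has a vertical cell over $A_v$, or over $h\times\Delta$ for some neighbour $h$ of $v$. Then $|T|\le N/10$. Take $\lambda$ from Lemma 2(ii). On $K^V$, define the equivariant cocycle
$$\Omega=\sum_v\lambda_v\,\omega_v ,$$
where $\omega_v$ is the pullback of $\omega$ under the $v$th projection.

The equations in Lemma 2(ii) give $\Omega(w_{h\tau})=0$. So $\Omega$ extends to a cocycle over each $\Theta_{h\tau}$. Choose the zero extension whenever all neighbours of $h$ lie in $T$. Extend equivariantly to $K'$, and put $U=[\Omega]\in H^k(W;G)$. Then
$$(\psi\circ\mathrm{diag})^*U=\sum_v\lambda_v[\omega]=u .$$

The class $p^*U$ is represented by a cocycle supported on vertical cells, where it equals $\Omega$. A vertical cell of $E$ over $A_v$ lies in $K_v$, and $\lambda_v=0$. A vertical cell of $E$ over $h\times\Delta$ lies in some $\Theta_{h\tau}$ on which $\Omega=0$. So the cocycle vanishes on $E$. ∎

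**Proposition 5.** *Let $2\le k<m\le n$ and $d\ge1$. Every full class $\zeta\in H_m(B[d])$ is $k$-negligible.*

*Proof.* Use descending induction on $d$, starting from (4.2). Write $B[d]=B'[1]$, where $B'=B[d-1]$, and apply Proposition 4 over $B'$.

For $S\subset V$, let $\mathrm{diag}^S:B'[1]\to B'[S]$ be the diagonal and $\iota_S:B'[S]\to B'[V]$ the inclusion. Expanding $1=\prod_{v\in V}((1-\chi_v)+\chi_v)$ in homology gives
$$\mathrm{diag}_*\zeta=\sum_{S\subset V}\iota_{S*}\zeta_S,\qquad \zeta_S=\prod_{v\in S}(1-\chi_v)\,\mathrm{diag}^S_*\zeta .$$

Since $\zeta$ is full, $\zeta_\emptyset=0$ and $\zeta_{\{v\}}=\zeta$. The collapses of the first $d-1$ coordinates commute with all these maps. So $\zeta_S$ is full in $B[d-1+|S|]$, and for $|S|\ge2$ it is $k$-negligible by induction. By Lemma 3(a) and (d), the class
$$(\psi\circ\mathrm{diag})_*\zeta-p_*[z]=\sum_{|S|\ge2}\psi_*\iota_{S*}\zeta_S$$
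is $k$-negligible. Now apply Lemma 3(c). ∎

## 6. One target for all dimensions

**Proposition 6.** *Let $1\le k\le n-1$ and $\varepsilon,L>0$. There are a $(k,L)$-shield $(f,p)$ for $X$ with target $W$, a map of spaces $s:X\to W$, and a cycle $z$ in $P$ of mass less than $\varepsilon$, such that*
$$f_*[X]=s_*[X]+p_*[z].$$
*Moreover, the classes $U$ in (S2) can be chosen with $s^*U=0$.*

*Proof.* For $k=1$, take $W=X$, $f=s=\mathrm{id}$ and $P=\emptyset$.

Suppose we have such data for $k-1$, with mass less than $\varepsilon/2$. Form $W[1]$ using the complex $K$ for the index $k$. Let $o:W\to W[1]$ be the section given by $*$. Let $f^\sharp:X\to W[1]$ be induced by
$$\tilde x\mapsto(\tilde f(\tilde x),\tilde x)\in\tilde W\times K .$$
The class $\zeta=f^\sharp_*[X]-o_*f_*[X]$ is full. By Proposition 5, there are a $(k,L)$-shield $(f',p')$ for $W[1]$ and a cycle $z'$ of mass less than $\varepsilon/2$ with $p'_*[z']=f'_*\zeta$. As the new $f$, $s$, $p$ and $z$, take
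$$f'f^\sharp,\qquad f'os,\qquad f'op\sqcup p',\qquad z+z'.$$
The homology identity and (S1) are immediate.

Let $u\in H^i(X;G)$, and let $E\sqcup E'\subset P\sqcup P'$ be $(i,L)$-small. We first find a class on $W[1]$ that pulls back to $u$ under $f^\sharp$, and to zero under $os$ and $op|_E$.

- If $i<k$, take $\mathrm{pr}^*U$, where $U$ comes from the previous stage.
- If $i=k$, represent $u$ by an equivariant simplicial cocycle on $\tilde X$. Extend it by zero over the cone to a cocycle $\omega$ on $K$. Then $f^{\sharp*}[\omega]=u$ and $o^*[\omega]=0$.

Applying (S2) for $(f',p')$ to this class and to $E'$ completes the induction. ∎

## 7. Pulling back to the manifold

Let $W$ be a space that is a simplicial complex, and let $z=\sum a_\sigma\sigma$ be a simplicial $m$-cycle. A PL map $F$ *realizes $z$* on an $m$-dimensional polyhedron $Z$ if the following holds. There are disjoint PL $m$-discs in $Z$, with $|a_\sigma|$ of them mapped homeomorphically onto each $\sigma$, and the rest of $Z$ maps into a polyhedron of dimension less than $m$.

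The next lemma is the classical Hopf trick; compare [Wh], [B1] and [Br].

**Lemma 7.** *Let $Z$ be a compact polyhedron of dimension $m\ge3$. Let $\Sigma$ be a subpolyhedron of dimension at most $m-2$ whose complement is a connected PL $m$-manifold. Let $F:Z\to W$ restrict to a PL map $\Sigma\to W^{(m-1)}$. Assume that $\pi_1(Z\setminus\Sigma)\to\pi$ is onto and that $F^*\mathcal O$ is the orientation system of $Z\setminus\Sigma$. If $z$ represents $F_*[Z]$, then $F$ is homotopic rel $\Sigma$ to a PL map into $W^{(m)}$ realizing $z$.*

*Proof.* Make $F$ a PL map into $W^{(m)}$. In each $m$-simplex, expand a small simplex of regular values onto the whole simplex. Now finitely many disjoint discs map homeomorphically onto $m$-simplices, and the rest maps into $W^{(m-1)}$. The signed count of the discs is a cycle homologous to $z$.

In a small ball away from $\Sigma$ and the discs, we can add to $F$ the boundary sphere of any $(m+1)$-simplex, joined by a path in $W^{(m-1)}$. This preserves the homotopy class. So we may assume that the signed count equals $z$.

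Suppose two discs cover the same simplex with opposite signs. The cover of $Z\setminus\Sigma$ induced from $\tilde W$ is connected. Choose lifts of the two discs that cover the same simplex of $\tilde W$. Join them by a path that otherwise avoids all lifted discs. Since $m\ge3$, we can make its projection an embedded arc.

A regular neighbourhood of the arc and the two discs is a ball. By the relative Hurewicz theorem, $F$ on this ball represents zero in $\pi_m(W^{(m)},W^{(m-1)})=C_m(\tilde W)$. So the ball can be deformed into $W^{(m-1)}$ rel boundary. Cancel all opposite pairs in this way. Finish by relative simplicial approximation in $W^{(m-1)}$ outside the discs. ∎

Now let $Q\subset W$ be a nonempty finite subcomplex with a piecewise smooth metric. Let $F:X\to W$ be a PL map that realizes cycles $z_i$ of $Q$ on finitely many subpolyhedra $Z_i\subset X$.

Choose a finite subcomplex $W_0\supset Q\cup F(X)$ and extend the metric to a piecewise smooth metric $g_W$ on $W_0$. Compose $F$ with a PL self-map of $W_0$ that is homotopic to the identity and retracts a neighbourhood of $Q$ onto $Q$. The new map still realizes the $z_i$, and all the discs now lie in the interior of $F^{-1}(Q)$. Subdivide $X$ so that $F$ is affine on simplices and $F^{-1}(Q)$ and the $Z_i$ are subcomplexes.

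A smooth metric $g$ on $X$ is *$\kappa$-adapted* if $|dF|\le1$ on the simplices of $F^{-1}(Q)$ and $|dF|\le\kappa$ on all other simplices.

**Lemma 8.** *For all $0<\kappa<1$ and $\varepsilon>0$, there is a $\kappa$-adapted metric with $\mathrm{vol}_g(Z_i)\le\mathrm{vol}(z_i)+\varepsilon$ for every $i$.*

*Proof.* Choose a continuous function $\phi\ge1$ that equals 1 on the discs and $\kappa^{-2}$ outside $F^{-1}(Q)$. Put $q=\phi\,F^*g_W$. This form is degenerate along $Z_i$ outside its discs, so $\mathrm{vol}_q(Z_i)=\mathrm{vol}(z_i)$. It suffices to find a smooth $g\ge q$ whose volume on every simplex, of every dimension, is close to that of $q$.

Fix a smooth background metric $g_0$ and $t>0$. For $x$ in an open simplex $\sigma$, let $\Pi$ be the $g_0$-orthogonal projection onto $T_x\sigma$. The forms $q$ on the simplices containing $x$ are uniformly bounded and agree on $T_x\sigma$. So there is a constant $C_t$, independent of $x$, such that
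$$g_x(\xi)=(q+tg_0)(\Pi\xi)+C_t\,g_0(\xi-\Pi\xi)$$
strictly dominates all of them. Extend $g_x$ smoothly to a neighbourhood $O_x$ on which $q<g_x\le C'_tg_0$, and on which $g_x\le q+2tg_0$ along $\sigma$. Here $C'_t$ is also independent of $x$.

Choose a compact subset $\rho^\circ$ of each open simplex $\rho$. Shrink $O_x$ so that it misses $\rho^\circ$ for all $\rho\ne\sigma$. A partition of unity gives a metric with $q\le g\le C'_tg_0$ everywhere and $g\le q+2tg_0$ along each $\sigma^\circ$. Take $t$ small, and then take the sets $\sigma^\circ$ of nearly full measure. ∎

**Lemma 9.** *Given $L$, the following hold for every $\kappa$-adapted metric $g$ when $\kappa$ is small enough.*

*(a) If $\gamma$ is a loop of $g$-length $\ell\le L$, then $F\gamma$ is freely homotopic to a loop in $Q$ of length at most $\ell$.*

*(b) Let $2\le k\le n$, and let $Z\subset X$ be compact with $\mathcal H_g^k(Z)\le L$. There is a compact $Z'\subset Q$ with $\mathcal H^k(Z')\le\mathcal H_g^k(Z)$ such that, for every $U\in H^k(W;G)$, the condition $U|_{Z'}=0$ implies $(F^*U)|_Z=0$.*

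*The threshold for $\kappa$ is uniform over uniformly bi-Lipschitz families of metrics on $W_0$.*

*Proof.* (a) The part of $F\gamma$ outside $Q$ has length at most $\kappa L$. If $F\gamma$ misses $Q$, it is contractible for small $\kappa$. Otherwise it lies in a fixed regular neighbourhood of $Q$. Compose it with a PL retraction $r$ of this neighbourhood onto $Q$. If $\kappa\,\mathrm{Lip}(r)\le1$, the resulting loop has speed at most that of $\gamma$ almost everywhere.

(b) The set $F(Z)\cap Q$ has measure at most $\mathcal H_g^k(Z\cap F^{-1}Q)$. The set $F(Z)\setminus Q$ has measure at most $\kappa^k\mathcal H_g^k(Z\setminus F^{-1}Q)$.

Push the image radially out of the simplices of dimension greater than $k$ that are not in $Q$, in order of decreasing dimension. For $\xi$ in a fixed interior ball of such a simplex, the projection from $\xi$ has local Lipschitz constant at most $C/|x-\xi|$. The function $|x-\xi|^{-k}$ is integrable in $\xi$. Averaging therefore gives a centre outside the image for which the measure of the moved part grows by at most a constant factor.

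After these steps, the image of $F(Z)\setminus Q$ has measure at most $C'\kappa^k\mathcal H_g^k(Z\setminus F^{-1}Q)$. For small $\kappa$, we have $C'\kappa^k\le1$, and the image misses an interior point of each $k$-simplex not in $Q$. Push it out of these simplices too.

Thus $F|_Z$ is homotopic to a map $F':Z\to Q\cup W_0^{(k-1)}$ whose image has measure at most $\mathcal H^k_g(Z)$. Put $Z'=(F'(Z)\cap Q)\cup Q^{(k-1)}$. The set $Z'\cup W_0^{(k-1)}$ contains $F'(Z)$, and it is obtained from $Z'$ by attaching cells of dimension less than $k$. So its degree $k$ cohomology injects into that of $Z'$. This proves (b).

All constants used are uniform over uniformly bi-Lipschitz families. ∎

### Proof of Theorem A

Apply Proposition 6 with parameters $n-1$, $\varepsilon/2$ and $C_nL$. Give $Q=X\sqcup P$ the metric $g_0$ on $X$ and the prism metric on $P$. Replace $W$ by a homotopy equivalent simplicial complex, and then by the mapping cylinder of a simplicial approximation to $s\sqcup p$. We may thus assume that $s\sqcup p$ is the inclusion of a subcomplex.

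The cycle $[X]+z$ in $Q$ represents $f_*[X]$ and has volume at most $\mathrm{vol}(g_0)+\varepsilon/2$. By Lemma 7 with $\Sigma=\emptyset$, the map $f$ is homotopic to a map $F$ realizing this cycle on $X$. Choose $\kappa$ by Lemma 9, and then choose $g$ by Lemma 8 with error $\varepsilon/2$. This gives (a).

For (b), let $\gamma$ have length $\ell\le L$. By Lemma 9(a), $F\gamma$ is freely homotopic to a loop $\gamma'$ in $Q$ of length at most $\ell$. If $\gamma'$ lies in $P$, it is null-homotopic in $W$ by Lemma 1 and (S1), so $\gamma$ is null-homotopic. If $\gamma'$ lies in $X$, it is freely homotopic to $\gamma$, because $f$ and $s$ induce the same bijection on conjugacy classes of $\pi$.

For (c), let $u\in H^k(X;G)$, and take $Z'$ from Lemma 9(b). By Lemma 1, $Z'\cap P$ deforms into a $(k,C_nL)$-small subcomplex $E$. Proposition 6 gives a class $U$ with $F^*U=u$ that vanishes on $E$ and on $X\subset Q$. Hence $U|_{Z'}=0$, and so $u|_Z=0$.

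The statement for homology follows from the natural isomorphism
$$H^k(\,\cdot\,;\mathrm{Hom}(G,\mathbb Q/\mathbb Z))\cong\mathrm{Hom}(H_k(\,\cdot\,;G),\mathbb Q/\mathbb Z),$$
since homomorphisms to $\mathbb Q/\mathbb Z$ detect nonzero elements. ∎

## 8. Proof of Theorem B

Now $\pi=1$ and $\mathcal O=\mathbb Z$. The set $J$ contains $n$, but neither $1$ nor $n-1$. Put $L=\max t_m$ and $\varepsilon=\frac14\min t_m$. Choose nonzero classes $\alpha_m\in H_m(X)$ for $m\in J$, with $\alpha_n=[X]$.

**The target.** We construct an $(n-1,C_nL)$-shield $(f,p)$ for $X$, maps $b_m:S^m\to W$, and cycles $z_m$ in $P$ of mass less than $\varepsilon$, such that
$$f_*\alpha_m=p_*[z_m]+b_{m*}[S^m]\qquad(m\in J). \tag{8.1}$$
If $2\in J$, we also arrange that $z_2=0$.

Repeat the induction of Proposition 6 without the map $s$. Start with $W$ a point, and let $k$ run from 2 to $n$. At stage $k$, consider the full classes
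$$\zeta_m=f^\sharp_*\alpha_m-o_*f_*\alpha_m\in H_m(W\times K).$$

- If $m<k$, then $\zeta_m=0$ by (4.2).
- If $m=k$, then $\zeta_m$ comes from $H_k(K)$. It is spherical by the Hurewicz theorem, and this defines $b_k$.
- If $m>k$, then $\zeta_m$ is $k$-negligible by Proposition 5.

Treat the classes with $m>k$ one after another, using Lemma 3(a) and (b). This gives a single shield for $W\times K$ in which each of them is represented with mass less than $\varepsilon/n$. At $k=n$, use the identity shield with empty prism complex. The verification of (S1) and (S2) is unchanged. At the end we have (8.1).

As in Section 7, arrange that $Q=P\sqcup\bigsqcup_{m\in J}S^m$ is a subcomplex of a simplicial complex $W$. Give each sphere volume 1.

**The map.** For $m\in J$ with $m<n$, represent $\alpha_m$ by a PL map from an oriented pseudomanifold. By taking connected sums, make its regular part connected. Put these maps in general position, and call their images $Z_m$. Put $Z_n=X$.

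All these dimensions $m<n$ satisfy $m\le n-2$. So each $Z_m$, including $Z_n$, has a subpolyhedron $\Sigma_m$ of dimension at most $m-2$ that contains its singularities and its intersections with the $Z_i$ for $i<m$. The complement $Z_m\setminus\Sigma_m$ is a connected oriented manifold.

We deform $f$ to realize $z_m+[S^m]$ on $Z_m$, in increasing order of $m$. For $m=2$, maps $Z_2\to W$ are classified by $H^2(Z_2;\pi_2W)\cong H_2(W)$. So $f|_{Z_2}$ is homotopic to a degree one collapse onto $S^2$, which we can choose to realize $[S^2]$.

For $m\ge3$, the earlier $Z_i$ already map into $W^{(m-1)}$. Keeping them fixed, move $\Sigma_m$ into $W^{(m-1)}$ by a homotopy ending in a PL map. Apply Lemma 7, and extend the homotopies over $X$. This produces one PL map $F$ realizing all the cycles.

**The metrics.** Prepare $F$ as in Section 7, and take a $\kappa$-adapted metric $g$ from Lemma 8. Choose a smooth partition of unity $\phi_0,(\phi_m)_{m\in J}$ on $X$ with $\phi_0=1$ on $F^{-1}(P)$ and $\phi_m=1$ on $F^{-1}(S^m)$. For $y$ in the box $\prod_{m\in J}[t_m/2,t_m]$, put
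$$g_y=\Big(\phi_0+\sum_{m\in J}y_m^{2/m}\phi_m\Big)g .$$

Rescale the metric of $W_0$ in the same manner, so that $S^m$ has volume $y_m$ and $P$ is unchanged. All the conformal factors are bounded above and below in terms of the $t_m$. Hence $g_y$ is $C\kappa$-adapted for the rescaled metric. For small $\kappa$, Lemma 9 applies to every $y$ in the box. We claim that
$$y_m\le\mathrm{sys}_m(g_y;\mathbb Z)\le y_m+2\varepsilon\qquad(m\in J). \tag{8.2}$$

The upper bound is given by $Z_m$, once the error in Lemma 8 is small enough. The lower bound for $m=n$ holds because $F$ maps $F^{-1}(S^n)$ onto $S^n$ without increasing volume.

For $m<n$, let $Z$ be compact with $\mathcal H^m_{g_y}(Z)<y_m$, and take $Z'$ from Lemma 9(b). Then $Z'$ misses a point of $S^m$, and the other spheres have no cohomology in degree $m$. So every degree $m$ class vanishes on $Z'\setminus P$. By Lemma 1 and (S2), each $u\in H^m(X;\mathbb Q/\mathbb Z)$ equals $F^*U$ for some $U$ that also vanishes on $Z'\cap P$. Hence $u|_Z=0$, and $Z$ supports no nontrivial integral $m$-cycle. This proves (8.2).

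The systoles of $g_y$ depend continuously on $y$, since nearby metrics are bi-Lipschitz close. By (8.2), the map
$$y\longmapsto\big(t_m+y_m-\mathrm{sys}_m(g_y;\mathbb Z)\big)_{m\in J}$$
sends the box to itself. By Brouwer's theorem it has a fixed point. At that point $\mathrm{sys}_m(g_y;\mathbb Z)=t_m$ for every $m\in J$. ∎
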